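\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GR}{\operatorname{GR}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\operatorname{SL}}

\title{Rigidity of joinings of unipotent flows\\ with arbitrary flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

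\begin{document}
\maketitle

\begin{abstract}
We determine which ergodic flows are disjoint from a weakly mixing unipotent flow $u_t=\exp(tU)$ on a finite volume homogeneous space $G/\Gamma$. When $G$ is semisimple and $\Gamma$ is irreducible, every flow that is not disjoint from $u_t$ has Ratner's Kakutani invariant at least $\GR(U)-3$, and this bound is attained. In particular, if $\GR(U)>3$, then $u_t$ is disjoint from every loosely Kronecker flow. Dong, Kanigowski and Wei proved this for cocompact lattices and three families of flows. We also show that $u_t$ is disjoint from every flow with Ratner's property unless it has a horocycle flow as a factor. The results hold, with the appropriate exponent, for all lattices in all connected Lie groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Two measure preserving flows are \emph{disjoint} if the product measure is their only joining. When both flows are unipotent, Ratner's measure classification \cite{Ra91} shows that every ergodic joining is homogeneous, so disjointness becomes an algebraic question. This paper concerns the case in which only one of the two flows is unipotent.

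Dong, Kanigowski and Wei \cite{DKW} considered a unipotent flow $u_t=\exp(tU)$ on $G/\Gamma$, where $G$ is semisimple, $\Gamma$ is cocompact and irreducible\footnote{Irreducibility enters their Theorem 1.1 through their Proposition 4.1. It is needed: a product of two horocycle flows has $\GR=6$.}, and the growth rate $\GR(U)$ exceeds $3$. They proved that $u_t$ is disjoint from three families: $C^1$ time changes of horocycle flows on compact quotients, uniformly parametrized horocycle flows in variable negative curvature, and sufficiently smooth time changes of bounded type Heisenberg nilflows. Their proof verifies a strengthening of Ratner's shearing property for each family. They also observed that all these flows are loosely Kronecker, whereas by \cite{KVW} no non-trivial factor of $u_t$ is. This excludes common factors, which is weaker than disjointness \cite{Ru}. Later work has treated joinings of regular time changes on quotients of Lorentz groups \cite{Ta}, and isomorphisms and factor maps between time changes of unipotent flows \cite{AFR,LW,NW}.

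Our aim is to let the second flow be arbitrary and to find the exact range in which disjointness holds. A unipotent flow has finitely many \emph{primitive factors} $X_i=G_i/\Gamma_i$, where $\Gamma_i$ is an irreducible lattice in a centre-free semisimple group $G_i$ without compact factors. Let $U_i$ be the generator of the flow on $X_i$. For an irreducible lattice in a semisimple group there is just one primitive factor, and $\GR(U_1)=\GR(U)$. We write $e(S_t,\log)$ for Ratner's invariant of Kakutani equivalence. All these notions are recalled in Section \ref{sec:def}.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $u_t$ be a non-trivial weakly mixing unipotent flow on $G/\Gamma$ with primitive factors $X_1,\dots,X_r$. Put
\[
d=\min_i \GR(U_i)-3,
\]
and let $S_t$ be any ergodic flow.
\begin{itemize}
\item[\textup{(A)}] The flows $u_t$ and $S_t$ are disjoint if and only if no compact group extension of $S_t$ has one of the $X_i$ as a factor.
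\item[\textup{(B)}] If $e(S_t,\log)<d$, then $u_t$ and $S_t$ are disjoint. If $d>0$, then $u_t$ is disjoint from every loosely Kronecker flow, and indeed from every loosely Bernoulli flow.
\item[\textup{(C)}] If $\dim G_i>3$ for all $i$ and $S_t$ has the R-property, then $u_t$ and $S_t$ are disjoint.
\end{itemize}
Parts \textup{(B)} and \textup{(C)} are optimal. The flow $u_t$ has a non-trivial factor with invariant exactly $d$, which is loosely Kronecker if $d=0$. If $\dim G_i=3$ for some $i$, then $u_t$ has a non-trivial factor with the R-property.
\end{theorem}

\begin{corollary}\label{cor:main}
An ergodic unipotent flow on a finite volume homogeneous space (not a point) is disjoint from all loosely Kronecker flows if and only if it is weakly mixing and $d>0$. In that case it is disjoint from every $L^1$ time change of
\begin{itemize}
\item the horocycle flow of a finite area hyperbolic surface, or of a compact negatively curved surface;
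\item an ergodic nilflow, of any step and with any frequencies;
\item an ergodic unipotent flow $\exp(tU')$ on a finite volume quotient of a linear semisimple group with $\GR(U')<d+3$.
\end{itemize}
\end{corollary}

Thus the compactness, smoothness and Diophantine assumptions in \cite[Theorem 1.1]{DKW} can all be dropped. By (C), that theorem also remains true when $\GR(U)=3$, unless $u_t$ has a horocycle factor. We do not treat time changes of $u_t$ itself; see the end of Section \ref{sec:kak}.

The proof of (A) combines Ratner's theorem with the method of Veech \cite{Ve} and del Junco and Rudolph \cite{dJR} for simple systems. See \cite{RT} for quasi-simple flows and \cite{Ra83} for the horocycle case. The main work is in (B). The idea of cutting a matching of two orbits into algebraic blocks, and showing that distinct blocks are far apart, comes from \cite{Ra79,Ra81,KVW,LW}. Those papers study matchings that cover almost all of an orbit segment. We need the exact exponent for matchings that cover only a small proportion of it, and only modulo a compact group (Proposition \ref{prop:match}). Part (C) is a variant of Ratner's shearing argument \cite{Ra83}. As in \cite{DKW}, we choose the displacement on the unipotent side, but we take it in the centralizer (compare \cite{KL}).

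\section{Definitions}\label{sec:def}

All flows are measurable and preserve a probability measure on a standard Borel space. We write $|A|$ for the Lebesgue outer measure of $A\subset\R$.

\subsection{Joinings, compact extensions, R-property}

A \emph{joining} of $(X,\mu,u_t)$ and $(Y,\nu,S_t)$ is a $(u_t\times S_t)$-invariant measure $\rho$ with marginals $\mu$ and $\nu$. Two ergodic flows that are not disjoint have an ergodic joining other than $\mu\otimes\nu$. We disintegrate $\rho=\int\rho_y\otimes\delta_y\,d\nu(y)$. For each $t$ we have $\rho_{S_ty}=(u_t)_*\rho_y$ for a.e.\ $y$. Hence
\[
\widehat\rho=\int\rho_y\otimes\rho_y\,d\nu(y)
\]
is a self-joining of $u_t$. Since $\int f\otimes f\,d\widehat\rho=\int(\int f\,d\rho_y)^2d\nu(y)$,
\begin{equation}\label{eq:hat}
\rho=\mu\otimes\nu\quad\Longleftrightarrow\quad\widehat\rho=\mu\otimes\mu.
\end{equation}

A \emph{compact group extension} of $S_t$ is a flow together with a commuting measure preserving action of a compact metrizable group, such that $S_t$ is the factor defined by the invariant sets of this group.

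\begin{definition}\label{def:R}
An ergodic flow $S_t$ on a $\sigma$-compact metric space $(Y,\nu)$ has the \emph{R-property} if there is a compact set $P\subset\R\setminus\{0\}$ with the following property. For every $\epsilon>0$ there is $\kappa>0$ such that for every $M_0$ there are $\delta>0$ and $Z\subset Y$, $\nu(Z)\geq1-\epsilon$, for which the following holds. If $y,y'\in Z$ lie on different orbits and $\dist(y,y')<\delta$, then there are $p\in P$ and an interval
\begin{equation}\label{eq:I}
I=\pm[M,M+L],\qquad M\geq M_0,\quad L\geq\kappa M,
\end{equation}
such that $|\{t\in I:\dist(S_ty,S_{t+p}y')<\epsilon\}|\geq(1-\epsilon)|I|$.
\end{definition}

This is the switchable weak form of Ratner's property \cite{FK}. It holds for horocycle flows \cite{Ra83}, and it is implied by the strong R-property of \cite{DKW}.

\subsection{Kakutani equivalence and Ratner's invariant}

Two ergodic flows are \emph{Kakutani equivalent} if one is isomorphic to an $L^1$ time change of the other. A flow is \emph{loosely Kronecker} if it is Kakutani equivalent to an irrational linear flow on the $2$-torus. These are the aperiodic loosely Bernoulli flows of zero entropy, and factors of loosely Bernoulli flows are loosely Bernoulli \cite{Ka,ORW}.

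Let $\cP$ be a finite partition of $Y$. An \emph{$(\epsilon,\cP,T)$-matching} from $y$ to $y'$ is an increasing absolutely continuous bijection $h:A\to A'$ between subsets of $[0,T]$ of measure greater than $(1-\epsilon)T$, such that $|h'-1|<\epsilon$ and $\cP(S_ty)=\cP(S_{h(t)}y')$ for $t\in A$. In particular, $h$ changes the measure of subsets of $A$ by a factor between $1-\epsilon$ and $1+\epsilon$. The \emph{ball} with centre $y$ consists of all $y'$ for which such a matching exists. Let $N_T(\epsilon,\cP)$ be the least number of balls whose union has measure greater than $1-\epsilon$, and put
\[
e(S_t,\log)=\sup_{\cP}\ \lim_{\epsilon\to0}\ \liminf_{T\to\infty}\frac{\log N_T(\epsilon,\cP)}{\log T}.
\]
This number is invariant under Kakutani equivalence and vanishes for loosely Kronecker flows \cite{Ra81}.

\subsection{Unipotent flows}

Let $\Gamma$ be a lattice in a connected Lie group $G$, and let $\mu$ be the Haar probability measure on $X=G/\Gamma$. If $U\in\g$ and $\ad U$ is nilpotent, then left translation by $u_t=\exp(tU)$ is a \emph{unipotent flow}. If the Jordan blocks of $\ad U$ have sizes $m_n+1$, we put
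\[
\GR(U)=\frac12\sum_n m_n(m_n+1).
\]

\begin{theorem}[{\cite[Theorem 1.1]{KVW}}]\label{thm:KVW}
If $G$ is linear and semisimple and $u_t$ is ergodic, then $e(u_t,\log)\leq\GR(U)-3$. If $\GR(U)=3$, then $u_t$ is loosely Kronecker.
\end{theorem}

We call $(X,u_t)$ \emph{primitive} if $G$ is semisimple with trivial centre and no compact factors, $\Gamma$ is irreducible, and $U\neq0$. In this case $u_t$ is mixing, every non-trivial normal subgroup of $G$ acts ergodically, and $\Gamma$ meets every proper normal subgroup trivially.

For a general $G$, the quotient by the amenable radical is semisimple with trivial centre and no compact factors, and the image of $\Gamma$ in it is a lattice. This quotient splits as $G_1\times\dots\times G_r$ in such a way that the image $\Gamma_i$ of $\Gamma$ in each $G_i$ is an irreducible lattice (see \cite{Rag,KSS}). If $u_t$ is ergodic, then the flows induced on $X_i=G_i/\Gamma_i$ are primitive. These are the \emph{primitive factors} of $u_t$. We denote their measures by $\mu_i$.

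Let $\g_{\rm nc}$ be the ideal generated by the non-compact simple factors of a Levi subalgebra of $\g$, and let $G_{\rm nc}$ be the corresponding connected subgroup.

\begin{lemma}\label{lem:nc}
If $u_t$ is weakly mixing, then $G_{\rm nc}$ acts ergodically on $X$.
\end{lemma}

\begin{proof}
For semisimple $G$ this is clear, because $u_t\in G_{\rm nc}$. In general we use two results of Brezin and Moore \cite{BM} (see also \cite[Chapter 2]{KSS}). A homogeneous flow on $X$ is ergodic if and only if it is ergodic on the maximal solvable and maximal semisimple quotients of $X$. If $X$ carries a weakly mixing homogeneous flow, then its maximal solvable quotient is a point.

Choose a unipotent one-parameter subgroup $u'_t$ of a Levi subgroup that is non-trivial in every non-compact simple factor. It lies in $G_{\rm nc}$. By the Mautner phenomenon, a $u'_t$-invariant function on the maximal semisimple quotient is invariant under all non-compact simple factors. It is therefore $u_t$-invariant, hence constant. So $u'_t$ is ergodic on $X$.
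\end{proof}

For semisimple $G$, every ergodic unipotent flow is weakly mixing, again by the Mautner phenomenon.

\section{Disjointness criterion}\label{sec:crit}

\begin{theorem}\label{thm:crit}
Let $u_t$ be a weakly mixing unipotent flow and $S_t$ an ergodic flow. The following are equivalent:
\begin{itemize}
\item[\textup{(i)}] $S_t$ is not disjoint from $u_t$;
\item[\textup{(ii)}] $S_t$ is not disjoint from some primitive factor of $u_t$;
\item[\textup{(iii)}] some compact group extension of $S_t$ factors onto a primitive factor of $u_t$.
\end{itemize}
\end{theorem}

Let $\lambda$ be an ergodic self-joining of $u_t$. By Ratner's theorem \cite{Ra91}, $\lambda$ is the $F$-invariant probability measure on a closed orbit of a closed connected subgroup $F\subset G\times G$ that contains all $(u_t,u_t)$. Orbits of subgroups of smaller dimension are null sets, so the Lie algebra $\mathfrak f$ of $F$ projects onto both copies of $\g$. It follows that
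\[
\mathfrak k_1=\{W:(W,0)\in\mathfrak f\},\qquad\mathfrak k_2=\{W:(0,W)\in\mathfrak f\}
\]
are ideals of $\g$, and that $\mathfrak f$ is the preimage of the graph of an isomorphism $\g/\mathfrak k_1\to\g/\mathfrak k_2$. Moreover,
\begin{equation}\label{eq:prod}
\text{if the subgroup generated by $\exp\mathfrak k_1$ is ergodic on $X$, then }\lambda=\mu\otimes\mu.
\end{equation}
Indeed, the conditional measures of $\lambda$ over the second coordinate are invariant under this subgroup, and their average is $\mu$.

\begin{lemma}\label{lem:red}
If $u_t$ is weakly mixing and $S_t$ is disjoint from every $X_i$, then $S_t$ is disjoint from $u_t$.
\end{lemma}

\begin{proof}
Let $\rho$ be a joining. Almost every $\rho_y$ projects to $\mu_i$ on $X_i$, so $\widehat\rho$ projects to $\mu_i\otimes\mu_j$ on $X_i\times X_j$ for all $i,j$. These measures and $\mu$ are ergodic. Hence almost every ergodic component $\lambda$ of $\widehat\rho$ is a self-joining with the same projections. For such a $\lambda$, the algebra $\mathfrak f$ projects onto $\g_i\oplus\g_j$ for all $i,j$.

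Let $\mathfrak l$ be a non-compact simple factor of a Levi subalgebra, and let $p:\g\to\mathfrak l$ be the projection. Suppose that $\mathfrak l\not\subset\mathfrak k_1$. An ideal is the sum of its intersections with the radical and with the Levi subalgebra, so $p(\mathfrak k_1)=0$. There is then a surjective homomorphism $p':\g\to\mathfrak l$ with $p(W)=p'(W')$ for all $(W,W')\in\mathfrak f$. But $p$ factors through some $\g_i$ and $p'$ through some $\g_j$, so $\mathfrak f$ does not project onto $\g_i\oplus\g_j$. This contradiction shows that $\g_{\rm nc}\subset\mathfrak k_1$.

By Lemma \ref{lem:nc} and \eqref{eq:prod}, $\lambda=\mu\otimes\mu$. Hence $\widehat\rho=\mu\otimes\mu$, and \eqref{eq:hat} completes the proof.
\end{proof}

For a primitive flow, let $C$ denote the centralizer of $U$ in $G$.

\begin{proposition}\label{prop:str}
Let $(X,u_t)$ be primitive, and let $\rho\neq\mu\otimes\nu$ be an ergodic joining of $u_t$ with an ergodic flow $S_t$. There are $n\geq1$ and a compact subgroup $K\subset C$, with Haar probability measure $m_K$, such that for a.e.\ $y$
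\begin{equation}\label{eq:str}
\rho_y=\frac1n\sum_{j=1}^n\int_K\delta_{kx_j}\,dm_K(k),
\end{equation}
where $x_1,\dots,x_n$ depend on $y$ and lie on distinct $C$-orbits. If $c\in C$ and $(c\times\id)_*\rho=\rho$, then $c\in K$.
\end{proposition}

\begin{proof}
Let $\lambda\neq\mu\otimes\mu$ be an ergodic self-joining of $u_t$. By \eqref{eq:prod}, $\mathfrak k_1=0$. Hence $F$ is the graph of an automorphism $\phi$ of $G$ with $\phi(u_t)=u_t$. Choose a point $(\Gamma,g\Gamma)$ on the orbit carrying $\lambda$, and put $\psi(h)=g^{-1}\phi(h)g$. This orbit is
\[
\{(h\Gamma,g\psi(h)\Gamma):h\in G\}.
\]
It has finite volume, so $\Gamma\cap\psi^{-1}(\Gamma)$ has finite index in $\Gamma$. Only countably many automorphisms $\psi$ have this property, because $\Gamma$ is finitely generated and, by the Borel density theorem, an automorphism is determined by its restriction to a lattice. For a given $\psi$, the relation $g\psi(u_t)g^{-1}=u_t$ confines $g$ to a single coset $Cg_\psi$. Thus every non-product ergodic self-joining is carried by one of countably many $\sigma$-compact sets
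\[
R_\psi=\{(h\Gamma,cg_\psi\psi(h)\Gamma):h\in G,\ c\in C\}.
\]
The section of $R_\psi$ over any point of $X$ is a finite union of $C$-orbits.

By \eqref{eq:hat} and ergodic decomposition, $\widehat\rho(R_\psi)>0$ for some $\psi$. By Fubini's theorem, $\rho_y$ gives positive mass to a $C$-orbit for a set of $y$ of positive measure. The function $(x,y)\mapsto\rho_y(Cx)$ is invariant, so it equals a positive constant $\rho$-almost everywhere. Hence a.e.\ $\rho_y$ is carried by $n$ orbits of $C$, each of mass $1/n$.

Next, $C$ acts freely on $Cx$ for $\mu$-a.e.\ $x$. Otherwise, for some $\gamma\in\Gamma\setminus\{1\}$, the analytic set $\{g:g\gamma g^{-1}\in C\}$ would have positive measure and so equal $G$. Then $\gamma$ would lie in a normal subgroup contained in $C\neq G$, contrary to irreducibility.

We may therefore define, for $\rho$-a.e.\ $(x,y)$, a probability measure on $C$ by
\[
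\sigma_{x,y}(B)=n\,\rho_y(Bx).
\]
Since $C$ commutes with $u_t$, the map $(x,y)\mapsto\sigma_{x,y}$ is invariant, so it is a.e.\ equal to a single measure $\sigma$. We have $\sigma_{cx,y}(B)=\sigma_{x,y}(Bc)$, so $\sigma$ is invariant under right translation by $\sigma$-a.e.\ $c$. Let $K$ be the closed subgroup of all $c$ with this property. Then $\sigma$ is a right invariant probability measure on $K$. Hence $K$ is compact and $\sigma=m_K$, which proves \eqref{eq:str}.

If $c\in C$ preserves $\rho$, then it preserves a.e.\ $\rho_y$, and also each $C$-orbit. By freeness $c_*m_K=m_K$, so $c\in K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
A joining with a factor lifts to a joining with the whole flow. Together with Lemma \ref{lem:red}, this shows that (i) and (ii) are equivalent.

Assume (ii), and apply Proposition \ref{prop:str} to a non-product ergodic joining with $X_i$. Let $\widetilde Y$ be the set of all $(y,x_1,\dots,x_n)$ satisfying \eqref{eq:str}. The compact group $K^n\rtimes\operatorname{Sym}(n)$ acts transitively on the fibres of $\widetilde Y\to Y$ and commutes with $S_t\times u_t\times\dots\times u_t$. Give each fibre its invariant probability measure. We obtain a compact group extension of $S_t$, and the coordinate $x_1$ is a factor map onto $X_i$. So (iii) holds.

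Assume (iii). Let $(\widetilde Y,\widetilde\nu)$ be the extension, $K'$ its compact group, and $\pi:\widetilde Y\to X_i$ the factor map. The image of $\widetilde\nu$ in $X_i\times Y$ is a joining $\rho$, and
\[
\widehat\rho=\int_{K'}(\pi,\pi\circ k)_*\widetilde\nu\,dm_{K'}(k).
\]
If $\rho$ were the product, then $\widehat\rho=\mu_i\otimes\mu_i$ would be ergodic, so almost every integrand would equal $\mu_i\otimes\mu_i$. For a real $f\in L^2(\mu_i)$ of mean zero, the continuous function $k\mapsto\langle f\circ\pi,f\circ\pi\circ k\rangle$ would then vanish identically. Taking $k=1$ gives $f=0$, which is absurd. So (ii) holds.
\end{proof}

\section{Disjointness from flows with small Kakutani invariant}\label{sec:kak}

Throughout this section $(X,u_t)$ is primitive and $d=\GR(U)-3>0$.

\begin{theorem}\label{thm:kak}
If an ergodic flow $S_t$ is not disjoint from $u_t$, then there are a finite partition $\cP$ and $c>0$ such that
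\[
N_T(\epsilon,\cP)\geq cT^d
\]
for all $\epsilon\leq1/100$ and all sufficiently large $T$.
\end{theorem}

Fix a compact subgroup $K\subset C$. Give $\g$ the inner product associated with a Cartan involution, and put $\|g\|=\|\Ad g\|=\|g^{-1}\|$. Give $G$ the corresponding right invariant metric and $X$ the induced one. Let $B_\delta$ be the open $\delta$-ball around $1\in G$.

We say that $x$ is \emph{$(\theta,\delta,T)$-matched} with $x'$ if there are a measurable set $A\subset[0,T]$ with $|A|\geq\theta T$ and an increasing map $h:A\to[0,T]$ such that
\[
u_tx\in B_\delta K\,u_{h(t)}x'\qquad\text{for all }t\in A.
\]
The theorem will follow from the next estimate.

\begin{proposition}\label{prop:match}
For every $\theta\in(0,1)$ there are $\delta,b,T_0>0$ and a set $X'\subset X$ with $\mu(X')\geq3/4$ such that, for all $T\geq T_0$ and all $x'\in X$, the points of $X'$ that are $(\theta,\delta,T)$-matched with $x'$ lie in a set of measure at most $bT^{-d}$.
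\end{proposition}

Implied constants below depend only on $X$, $U$ and $K$, unless stated otherwise. The letter $D$ denotes such a constant, which we enlarge finitely many times.

\subsection{Divergence of nearby orbits}

The elements $H\in[U,\g]$ with $[H,U]=2U$ form a non-empty $K$-invariant affine space. By averaging, it contains a $K$-fixed point $H$. By Morozov's lemma there is a unique $V$ completing $U,H$ to an $\mathfrak{sl}_2$-triple, so $V$ is fixed by $K$ as well. Let $\mathfrak s$ be the span of $U,H,V$, and let $\mathfrak z$ be its centralizer. Then
\begin{equation}\label{eq:dec}
\g=\mathfrak s\oplus\mathfrak z\oplus\mathfrak m,\qquad\mathfrak m=\bigoplus_n\mathfrak m_n,
\end{equation}
where $\mathfrak m_n$ is an irreducible $\mathfrak s$-module of dimension $m_n+1\geq2$. We have $\sum_n\frac12m_n(m_n+1)=d$. For $L\geq1$ put
\[
a_L=\exp\bigl(\tfrac12(\log L)H\bigr),\qquad
\cW(L)=\Bigl\{\sum_nw_n:\ w_n\in\mathfrak m_n,\ \|w_n\|\leq L^{-m_n/2}\Bigr\}.
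\]
Thus $a_L^{-1}u_ta_L=u_{t/L}$, the element $a_L$ commutes with $K$, and $\operatorname{vol}\cW(L)\ll L^{-d}$.

Let
\[
v=U\wedge H\wedge V\in\textstyle\bigwedge^3\g,\qquad\omega=(v,U)\in\bigwedge^3\g\oplus\g.
\]
The stabilizer $Q$ of $v$ in $G$ has Lie algebra $\mathfrak s\oplus\mathfrak z$, the normalizer of $\mathfrak s$. Both $K$ and $u_t$ fix $\omega$.

The map $w\mapsto\exp(w)v$ on $\mathfrak m$ has injective derivative at $0$. We can therefore fix $\epsilon_0,\delta_1>0$ such that $\|\exp(w)v-v\|>\delta_1$ whenever $w\in\mathfrak m$ and $\|w\|=\epsilon_0$. For $g$ near $1$ define
\[
\ell(g)=\sup\{L:\ \|u_tg\omega-\omega\|\leq\delta_1\text{ for all }|t|\leq L\}.
\]
Note that $\ell(g)\to\infty$ as $g\to1$.

\begin{lemma}\label{lem:shape}
There are $\delta_0,b_0>0$ and a compact set $\Omega\subset Q$ such that, if $g\in B_{\delta_0}$ and $1\leq L\leq\ell(g)$, then
\[
a_L^{-1}ga_L\in\exp\bigl(b_0\cW(L)\bigr)\,\Omega.
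\]
\end{lemma}

\begin{proof}
For small $\delta_0$ we can write $g=\exp(w)sz$, where $w\in\mathfrak m$, $\|w\|<\epsilon_0$, and $s\in\exp\mathfrak s$, $z\in\exp\mathfrak z$ are close to $1$. We have $u_tgv=\exp(\Ad(u_t)w)v$. By continuity and the choice of $\delta_1$,
\begin{equation}\label{eq:wsmall}
\|\Ad(u_t)w\|<\epsilon_0\qquad\text{for }|t|\leq L.
\end{equation}
Choose a basis $W_{n,0},\dots,W_{n,m_n}$ of $\mathfrak m_n$ with $[U,W_{n,i}]=W_{n,i-1}$, $[U,W_{n,0}]=0$ and $[H,W_{n,i}]=(m_n-2i)W_{n,i}$. Write $w=\sum w_{n,i}W_{n,i}$. The $W_{n,0}$-coordinate of $\Ad(u_t)w$ is the polynomial $\sum_iw_{n,i}t^i/i!$, so \eqref{eq:wsmall} gives $|w_{n,i}|\ll L^{-i}$. The map $\Ad(a_L^{-1})$ multiplies $W_{n,i}$ by $L^{i-m_n/2}$. Hence $\Ad(a_L^{-1})w\in b_0\cW(L)$ for a suitable $b_0$.

Next, the vector
\[
\Ad(u_tg)U=\Ad\bigl(\exp(\Ad(u_t)w)\bigr)\Ad(u_ts)U
\]
is bounded for $|t|\leq L$. By \eqref{eq:wsmall}, so is $\Ad(u_ts)U$. View $s$ as a matrix $(s_{ij})\in\SL(2,\R)$ close to the identity. The $U$-coordinate of $\Ad(u_ts)U$ is $(s_{11}+ts_{21})^2$, so $|s_{21}|\ll1/L$. Therefore
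\[
a_L^{-1}sa_L=\begin{pmatrix}s_{11}&s_{12}/L\\Ls_{21}&s_{22}\end{pmatrix}
\]
is bounded. Finally, $z$ commutes with $a_L$.
\end{proof}

\subsection{Points with exceptional stabilizers}

The next lemma is where we use both $\GR(U)>3$ and irreducibility.

\begin{lemma}\label{lem:exc}
There are $\beta,\kappa>0$ such that, for all large $L$, the set
\[
\cE_L=\bigl\{x\in X:\ \eta x=x\text{ for some }\eta\in G\setminus\{1\}\text{ with }\|\eta\|\leq L^\beta,\ \|\eta v-v\|\leq L^{-1/3}\bigr\}
\]
has measure at most $L^{-\kappa}$.
\end{lemma}

\begin{proof}
Let $\cV$ be the linear span of $Gv$. We first show that
\begin{equation}\label{eq:dio}
\|(\gamma-1)|_{\cV}\|\gg\|\gamma\|^{-D}\qquad\text{for all }\gamma\in\Gamma\setminus\{1\}.
\end{equation}
Since $\mathfrak m\neq0$, the action of $G$ on $\cV$ is non-trivial. Its kernel is a product of simple factors of $G$, and the quotient by the kernel embeds as a closed subgroup of $\operatorname{GL}(\cV)$. Let $G'$ be a simple factor outside the kernel, and let $\gamma'$ be the $G'$-component of $\gamma$. Then
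\[
\|(\gamma-1)|_{\cV}\|\gg\min(1,\|\Ad\gamma'-1\|).
\]
If $G$ is simple, \eqref{eq:dio} follows from the discreteness of $\Gamma$. Otherwise we use the arithmeticity theorem of Margulis \cite[Chapter IX]{Ma}. It provides a number field $k$ and an absolutely simple adjoint $k$-group $\mathbf G$ with two properties. The simple factors of $G$ are the non-compact groups $\mathbf G(k_\sigma)^0$, where $\sigma$ is an archimedean place. The lattice $\Gamma$ lies in $\mathbf G(k)$ and is commensurable with the group of integral points. In a $k$-basis, the matrix entries of $\Ad\gamma-1$ therefore have bounded denominators, and all their conjugates are $O(\|\gamma\|)$. A non-zero entry has norm $\gg1$ over $\mathbb Q$, so each of its conjugates is $\gg\|\gamma\|^{-[k:\mathbb Q]}$ in absolute value. This proves \eqref{eq:dio}.

Since $G$ has no compact factors, $\g$ has a basis $E_1,\dots,E_N$ of nilpotent elements. Choose a small cube $J\subset\R^N$ centred at $0$ on which
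\[
g(\mathbf t)=\exp(t_1E_1)\cdots\exp(t_NE_N)
\]
is a chart. By analyticity, the vectors $g(\mathbf t)^{-1}v$ with $\mathbf t\in J$ span $\cV$.

Put $R=L^\beta$. The measure of the complement of a ball in $X$ decays exponentially with the radius \cite[Section 5]{KM}. Hence, outside a set of measure $O(R^{-\kappa_0})$ with $\kappa_0>0$, every $x\in X$ can be written as $g\Gamma$ with $\|g\|\leq R$. If such a point lies in $\cE_L$, then $\eta=g\gamma g^{-1}$ with $\gamma\in\Gamma\setminus\{1\}$ and $\|\gamma\|\leq R^3$. There are $O(R^D)$ such elements $\gamma$. Moreover, $\{\|g\|\leq R\}$ is covered by $O(R^D)$ sets $g(J)g_0$ with $\|g_0\|\leq R$.

Fix $\gamma$ and $g_0$, and consider
\[
\Phi(\mathbf t)=g(\mathbf t)\,g_0\gamma g_0^{-1}\,g(\mathbf t)^{-1}v-v.
\]
This is a polynomial map of degree at most a constant $D_0$. By \eqref{eq:dio},
\[
\sup_J\|\Phi\|\gg\|(g_0\gamma g_0^{-1}-1)|_{\cV}\|\gg R^{-D}.
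\]
The Remez inequality of Brudnyi and Ganzburg \cite{BG} says that the subset of $J$ on which $\|\Phi\|\leq\epsilon\sup_J\|\Phi\|$ has measure $O(\epsilon^{1/D_0})$. Summing over $\gamma$ and $g_0$, we obtain
\[
\mu(\cE_L)\ll R^{-\kappa_0}+R^{2D}\bigl(R^DL^{-1/3}\bigr)^{1/D_0}.
\]
For small $\beta$, both terms are negative powers of $L$.
\end{proof}

\subsection{Partial matchings}

\begin{proof}[Proof of Proposition \ref{prop:match}]
Put $L_j=2^j$ and $M_j=L_j^\alpha$, where $\alpha>0$ is a small constant fixed in Step 2. Let $j_0$ be large in terms of $\theta$ and $\alpha$, and set
\[
\cE=\bigcup_{j\geq j_0}a_{L_j}\cE_{L_j}.
\]
By Lemma \ref{lem:exc} we may assume that $\mu(\cE)\leq\theta/16$. By the maximal ergodic inequality, the set
\[
X'=\bigl\{x:\ |\{t\in[0,T]:u_tx\in\cE\}|\leq\theta T/4\text{ for all }T>0\bigr\}
\]
has measure at least $3/4$. Choose $\delta\leq\delta_0$ so that $\ell\geq L_{j_0}$ on $B_\delta$.

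Suppose that $x\in X'$ is $(\theta,\delta,T)$-matched with $x'$ by $h:A\to[0,T]$. Fix lifts $\tilde x,\tilde x'\in G$. For each $t\in A$ choose $g_t\in B_\delta$, $k_t\in K$ and $\gamma_t\in\Gamma$ with
\begin{equation}\label{eq:lift}
u_t\tilde x\gamma_t=g_tk_tu_{h(t)}\tilde x'.
\end{equation}
We only use subadditivity of outer measure, so these choices need not be measurable.

\medskip\noindent\textbf{Step 1: one lattice element accounts for little time.} For all $\gamma\in\Gamma$ and $L>0$,
\begin{equation}\label{eq:step1}
|\{t\in A:\ \gamma_t=\gamma,\ \ell(g_t)<2L\}|\leq4DL.
\end{equation}
Indeed, put $\xi=\tilde x\gamma(\tilde x')^{-1}\omega$. If $\gamma_t=\gamma$, then \eqref{eq:lift} gives $g_t\omega=u_t\xi$. So $\ell(g_t)$ is the distance from $t$ to the complement of
\[
\{s\in\R:\ \|u_s\xi-\omega\|^2\leq\delta_1^2\}.
\]
This set is defined by a polynomial inequality of bounded degree, so it has at most $D$ boundary points. Every $t$ in \eqref{eq:step1} lies within $2L$ of one of them.

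\medskip\noindent\textbf{Step 2: distinct lattice elements are far apart.} For $j\geq j_0$ let
\[
A_j=\{t\in A:\ u_tx\notin\cE,\ L_j\leq\ell(g_t)<2L_j\}.
\]
Write $L=L_j$ and $M=M_j$. We claim that for $t,t'\in A_j$,
\begin{equation}\label{eq:step2}
|t+h(t)-t'-h(t')|\leq ML\quad\Longrightarrow\quad\gamma_t=\gamma_{t'}.
\end{equation}
Since $h$ is increasing, the hypothesis gives both $|t-t'|\leq ML$ and $|h(t)-h(t')|\leq ML$. By \eqref{eq:lift},
\[
(u_t\tilde x)\,\gamma_t\gamma_{t'}^{-1}\,(u_t\tilde x)^{-1}
=g_tk_t\,u_{h(t)-h(t')}\,k_{t'}^{-1}g_{t'}^{-1}\,u_{t'-t}.
\]
Denote this element by $\eta_0$, and put $\eta=a_L^{-1}\eta_0a_L$. Then $\eta$ fixes the point $a_L^{-1}u_tx$. Applying Lemma \ref{lem:shape} to $g_t$ and $g_{t'}$, we can write
\[
\eta=\exp(w)\,q\,\exp(-w')\,u_s,
\]
where $\|w\|,\|w'\|\ll L^{-1/2}$, $q\in Q$, $\|q\|\ll M^D$ and $|s|\leq M$. Both $q$ and $u_s$ fix $v$. After enlarging $D$ we therefore have
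\[
\|\eta\|\ll M^D,\qquad\|\eta v-v\|\ll M^DL^{-1/2}.
\]
Choose $\alpha$ with $D\alpha<\min(\beta,1/6)$. For large $j_0$ we get $\|\eta\|\leq L^\beta$ and $\|\eta v-v\|\leq L^{-1/3}$. But $a_L^{-1}u_tx\notin\cE_L$, so $\eta=1$. This proves \eqref{eq:step2}.

\medskip\noindent\textbf{Step 3: there is a long block.} The function $t+h(t)$ takes values in $[0,2T]$. Cover this interval by at most $2T/(M_jL_j)+1$ intervals of length $M_jL_j$. By \eqref{eq:step1} and \eqref{eq:step2},
\[
|A_j|\leq\frac{8DT}{M_j}+4DL_j.
\]
Put $c=\theta/(32D)$, and suppose that $\ell(g_t)<cT$ for every $t\in A$. Then $A_j$ is empty unless $L_j<cT$. Since $x\in X'$, we obtain
\[
|A|\leq\frac{\theta T}4+8DT\sum_{j\geq j_0}\frac1{M_j}+8DcT<\theta T
\]
for large $j_0$. This is a contradiction, so $\ell(g_t)\geq cT$ for some $t\in A$.

\medskip\noindent\textbf{Step 4: the volume estimate.} Let $T\geq T_0=1/c$ and $L=cT$. For the time $t$ just found, \eqref{eq:lift} and Lemma \ref{lem:shape} give
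\[
a_L^{-1}x\in u_{-t/L}\exp\bigl(b_0\cW(L)\bigr)\,\Omega K\,u_{h(t)/L}\,a_L^{-1}x'.
\]
Here $t/L$ and $h(t)/L$ lie in $[0,1/c]$, and $\Ad(u_s)$ preserves each $\mathfrak m_n$. Hence
\[
a_L^{-1}x\in\exp\bigl(b_1\cW(L)\bigr)\,\Omega_1\,a_L^{-1}x',
\]
where $b_1$ and the compact set $\Omega_1\subset Q$ depend on $\theta$ but not on $x$, $x'$ or $T$. The map $\mathfrak m\times Q\to G$, $(w,q)\mapsto\exp(w)q$, is a smooth map between manifolds of equal dimension. So the set $\exp(b_1\cW(L))\Omega_1$ has Haar measure $O_\theta(L^{-d})$. Projection to $X$ does not increase measure, and $a_L$ preserves $\mu$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kak}]
Let $\rho$ be a non-product ergodic joining, and let $n$ and $K$ be given by Proposition \ref{prop:str}. Apply Proposition \ref{prop:match} with $\theta=1/(2n)$. Since $N_T(\epsilon,\cP)$ can only increase as $\epsilon$ decreases, we may take $\epsilon=1/100$.

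Let $\Sigma(y)$ be the support of $\rho_y$, a union of $n$ orbits of $K$. The space of compact subsets of $X$ is separable in the Hausdorff metric. So there is a finite partition $\cP=\{P_0,P_1,\dots,P_m\}$ of $Y$ with $\nu(P_0)<\epsilon^2$ such that
\begin{equation}\label{eq:part}
\Sigma(y)\subset B_\delta\Sigma(y')\qquad\text{whenever }y,y'\in P_i,\ i\geq1.
\end{equation}
Let $Y'$ be the set of points $y$ such that \eqref{eq:str} holds, $\Sigma(S_ty)=u_t\Sigma(y)$ for a.e.\ $t$, and
\[
|\{t\in[0,T]:S_ty\in P_0\}|\leq\epsilon T\qquad\text{for all }T>0.
\]
By Fubini's theorem and the maximal inequality, $\nu(Y')\geq1-\epsilon$.

Suppose that $y,y'\in Y'$ lie in the same $(\epsilon,\cP,T)$-ball. Composing the two matchings with its centre, we get an increasing map $h$ into $[0,T]$ with $\cP(S_ty)=\cP(S_{h(t)}y')$. It is defined on a subset of $[0,T]$ of measure at least $(1-\epsilon)(1-2\epsilon)T$, and preimages of null sets under $h$ are null. Discard the times with $S_ty\in P_0$ and a further null set. By \eqref{eq:part}, on a set of times of measure at least $T/2$ we have
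\[
u_t\Sigma(y)\subset B_\delta\,u_{h(t)}\Sigma(y').
\]
Write $\Sigma(y')=Kx'_1\cup\dots\cup Kx'_n$. By the pigeonhole principle, every $x\in\Sigma(y)$ is $(\theta,\delta,T)$-matched with one of $x'_1,\dots,x'_n$.

Now take $N$ balls whose union $Y''$ has measure greater than $1-\epsilon$, and choose one point $y'\in Y'$ in each ball that meets $Y'$. The set
\[
\{(x,y):\ y\in Y'\cap Y'',\ x\in X'\cap\Sigma(y)\}
\]
has $\rho$-measure at least $3/4-2\epsilon>1/2$. By the preceding paragraph and Proposition \ref{prop:match}, for $T\geq T_0$ its projection to $X$ is covered by at most $nN$ sets of measure at most $bT^{-d}$. Hence $N\geq T^d/(2nb)$.
\end{proof}

\begin{remark}
Theorem \ref{thm:kak} allows any $L^1$ time change of $S_t$. It cannot allow every $L^1$ time change of $u_t$, because every aperiodic ergodic flow has a time change with a loosely Kronecker factor \cite{Ka,ORW}.
\end{remark}

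Our argument does not decide the following question, which is close to Question 2 of \cite{DKW}. What is missing is a version of Proposition \ref{prop:str} for time changes.
\begin{itemize}
\item \textbf{Question:} If $\GR(U)>3$, is every \emph{smooth} time change of a primitive flow $u_t$ disjoint from all loosely Kronecker flows?
\end{itemize}

\section{Disjointness from flows with the R-property}\label{sec:R}

In this section $\GR(U)=3$ is allowed.

\begin{theorem}\label{thm:R}
If $(X,u_t)$ is primitive and $\dim G>3$, then $u_t$ is disjoint from every flow with the R-property.
\end{theorem}

\begin{proof}
There is a nilpotent element $U'\in\g$ that commutes with $U$ and is not proportional to it. Indeed, decompose $\g$ as in \eqref{eq:dec}. If $\mathfrak m\neq0$, take a highest weight vector of some $\mathfrak m_n$. If $\mathfrak m=0$, then $\mathfrak z$ is a non-zero ideal without compact factors, and we take any non-zero nilpotent element of it. Put $c_s=\exp(sU')$.

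Suppose that $S_t$ has the R-property and that $\rho$ is a non-product ergodic joining. For $(s,t)\neq(0,0)$, the element $c_su_t\in C$ is unipotent and non-trivial, so it lies in no compact subgroup. By Proposition \ref{prop:str},
\begin{equation}\label{eq:free}
(c_su_t\times\id)_*\rho\neq\rho\qquad\text{for }(s,t)\neq(0,0).
\end{equation}

Give $X\times Y$ the sum metric. For probability measures on $X\times Y$, let $\mathsf D$ be the supremum of the differences of their integrals over all $1$-Lipschitz functions bounded by $1$. This metrizes weak convergence. Let $P$ be as in Definition \ref{def:R}. By \eqref{eq:free} and compactness,
\[
\Delta=\min_{p\in P}\mathsf D\bigl(\rho,(u_{-p}\times\id)_*\rho\bigr)>0.
\]
Let $\Lambda\geq1$ be a common Lipschitz constant of the maps $u_{-p}$, $p\in P$. Fix $\epsilon<\min(1/2,\Delta/(5+\Lambda))$, and let $\kappa$ be given by Definition \ref{def:R}.

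For an interval $I$ put
\[
E_I(x,y)=\frac1{|I|}\int_I\delta_{(u_tx,S_ty)}\,dt.
\]
Call $(x,y)$ \emph{generic} for $\rho$ if $E_{[0,T]}(x,y)$ and $E_{[-T,0]}(x,y)$ tend to $\rho$. By the theorems of Birkhoff and Egorov, there are $M_0$ and a set $\Xi$ of generic points with $\rho(\Xi)>1/2$ such that
\begin{equation}\label{eq:unif}
\mathsf D(E_{I+p}(x,y),\rho)<\epsilon
\end{equation}
for all $(x,y)\in\Xi$, all $p\in P\cup\{0\}$ and all $I$ as in \eqref{eq:I}. Let $\delta$ and $Z$ correspond to this $M_0$.

By separability, there is $Z_1\subset Z$ of diameter less than $\delta$ such that $\Xi_1=\Xi\cap(X\times Z_1)$ has positive measure. The projection of $\Xi_1$ to $X$ contains a set of positive measure, and this set meets its translate by $c_s$ for all small $s$. We can therefore find $s\neq0$ with $c_s\in B_\epsilon$, and points
\[
(x,y),\ (c_sx,y')\in\Xi_1.
\]

Suppose first that $y'=S_ty$ for some $t$. Then $(c_su_{-t}x,y)$ lies on the orbit of $(c_sx,y')$, so it is generic for $\rho$. It is also the image of $(x,y)$ under $c_su_{-t}\times\id$, so it is generic for $(c_su_{-t}\times\id)_*\rho$. This contradicts \eqref{eq:free}.

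Hence $y$ and $y'$ lie on different orbits, and Definition \ref{def:R} provides $p$ and $I$. Since $\dist(u_tx,u_tc_sx)<\epsilon$ for all $t$, we get
\[
\mathsf D\Bigl(E_I(x,y),\ \frac1{|I|}\int_I\delta_{(u_tc_sx,\,S_{t+p}y')}\,dt\Bigr)\leq4\epsilon.
\]
The second measure equals $(u_{-p}\times\id)_*E_{I+p}(c_sx,y')$. By \eqref{eq:unif},
\[
\mathsf D\bigl(\rho,(u_{-p}\times\id)_*\rho\bigr)\leq\epsilon+4\epsilon+\Lambda\epsilon<\Delta,
\]
which contradicts the definition of $\Delta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Part (A) is Theorem \ref{thm:crit}. Part (C) follows from Lemma \ref{lem:red} and Theorem \ref{thm:R}.

For (B) we may assume that $d>0$. Suppose that $S_t$ is not disjoint from $u_t$. By Lemma \ref{lem:red}, it has a non-product ergodic joining $\rho$ with some $X_i$. Theorem \ref{thm:kak} gives
\[
e(S_t,\log)\geq\GR(U_i)-3\geq d.
\]
In particular, $S_t$ is not loosely Kronecker.

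Now consider the factor of $S_t$ defined by $y\mapsto\rho_y$. By \eqref{eq:str}, it is a factor of an $n$-fold self-joining of $X_i$, so it has zero entropy. It is not disjoint from $X_i$, so its invariant is at least $d$. If $S_t$ were loosely Bernoulli, this factor would be loosely Kronecker or periodic, and its invariant would vanish. This proves (B).

For optimality, choose $i$ with $\GR(U_i)=d+3$. The factor $X_i$ is not disjoint from $u_t$. By Theorem \ref{thm:KVW} and (B), its invariant equals $d$, and it is loosely Kronecker if $d=0$. If $\dim G_i=3$, then $X_i$ is a horocycle flow, which has the R-property \cite{Ra83}. \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
An ergodic flow that is not weakly mixing shares a non-zero eigenvalue with some irrational linear flow on the $2$-torus, and so is not disjoint from it. The first assertion thus follows from Theorem \ref{thm:main}.

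Ratner's invariant vanishes for horocycle flows in constant and in variable curvature \cite{Ra78,KVW2}, and for nilflows \cite{Ka,ORW}. By Theorem \ref{thm:KVW}, it is at most $\GR(U')-3<d$ for the flows in the last item. It is unchanged by $L^1$ time changes, so (B) applies in each case.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFR} M. Artigiani, L. Flaminio, D. Ravotti, \emph{On rigidity properties of time-changes of unipotent flows}, arXiv:2209.01253.

\bibitem{BM} J. Brezin, C. C. Moore, \emph{Flows on homogeneous spaces: a new look}, Amer. J. Math. 103 (1981).

\bibitem{BG} Yu. Brudnyi, M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973).

\bibitem{dJR} A. del Junco, D. Rudolph, \emph{On ergodic actions whose self-joinings are graphs}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem{DKW} C. Dong, A. Kanigowski, D. Wei, \emph{Rigidity of joinings for some measure preserving systems}, arXiv:1812.05483.

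\bibitem{FK} B. Fayad, A. Kanigowski, \emph{Multiple mixing for a class of conservative surface flows}, Invent. Math. 203 (2016).

\bibitem{KL} A. Kanigowski, M. Lema\'nczyk, \emph{Flows with Ratner's property have discrete essential centralizer}, Studia Math. 237 (2017).

\bibitem{KVW} A. Kanigowski, K. Vinhage, D. Wei, \emph{Kakutani equivalence of unipotent flows}, Duke Math. J. 170 (2021); arXiv:1805.01501.

\bibitem{KVW2} A. Kanigowski, K. Vinhage, D. Wei, \emph{Horocycle flow on negative variable curvature surface is standard}, arXiv:1810.07755.

\bibitem{Ka} A. Katok, \emph{Monotone equivalence in ergodic theory}, Math. USSR Izv. 11 (1977).

\bibitem{KM} D. Kleinbock, G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem{KSS} D. Kleinbock, N. Shah, A. Starkov, \emph{Dynamics of subgroup actions on homogeneous spaces of Lie groups and applications to number theory}, Handbook of Dynamical Systems 1A, North-Holland, 2002.

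\bibitem{LW} E. Lindenstrauss, D. Wei, \emph{Time change rigidity for unipotent flows}, arXiv:2502.08081.

\bibitem{Ma} G. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{NW} H.-H. Nguyen, D. Wei, \emph{Rigidity of time changes of $\mathfrak{sl}_2$-induced unipotent flows on finite volume quotients}, arXiv:2611.15182.

\bibitem{ORW} D. Ornstein, D. Rudolph, B. Weiss, \emph{Equivalence of measure preserving transformations}, Mem. Amer. Math. Soc. 37 (1982), no. 262.

\bibitem{Rag} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{Ra78} M. Ratner, \emph{Horocycle flows are loosely Bernoulli}, Israel J. Math. 31 (1978).

\bibitem{Ra79} M. Ratner, \emph{The Cartesian square of the horocycle flow is not loosely Bernoulli}, Israel J. Math. 34 (1979).

\bibitem{Ra81} M. Ratner, \emph{Some invariants of Kakutani equivalence}, Israel J. Math. 38 (1981).

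\bibitem{Ra83} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem{Ra91} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem{Ru} D. Rudolph, \emph{An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math. 35 (1979).

\bibitem{RT} V. V. Ryzhikov, J.-P. Thouvenot, \emph{Disjointness, divisibility, and quasi-simplicity of measure-preserving actions}, Funct. Anal. Appl. 40 (2006).

\bibitem{Ta} S. Tang, \emph{Rigidity of joinings for time-changes of unipotent flows on quotients of Lorentz groups}, arXiv:2107.03295.

\bibitem{Ve} W. Veech, \emph{A criterion for a process to be prime}, Monatsh. Math. 94 (1982).

\end{thebibliography}

\end{document}
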